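\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\se}{\mathsf e}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{The boundary of the range of the three-dimensional voter model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
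\maketitle

\begin{abstract}
Let $R$ be the set of sites that ever hold opinion $1$ in the voter model on $\Z^3$ started from a single $1$. We prove that $x$ is a boundary site of $R$ with probability asymptotic to $c|x|^{-(1+\sqrt{17})/2}$. If the opinion survives for a time of order $n^2$, the boundary has of order $n^{(9-\sqrt{17})/2}$ sites, and its rescaled counting measure converges to a multiple of the boundary local time of super-Brownian motion. For the planar projection of $R$ the one-point exponent is $2\sqrt2$. Thus the irrational boundary exponents of super-Brownian motion are those of an interacting lattice model. We also prove Krapivsky's prediction for the monomer density in three-dimensional aggregation with a point source.
\end{abstract}

\section{Introduction}

We study the voter model $(\xi_t,t\ge0)$ on $\Z^3$ started from a single $1$. Thus $\xi_t$ is the set of sites with opinion $1$, $\xi_0=\{0\}$, and each site $x$ adopts the opinion of $y$ at rate $q(y-x)$. The kernel $q$ is a symmetric, irreducible, finite range probability with $q(0)=0$ and covariance matrix $\sigma^2\mathrm{Id}$. The nearest neighbour model is an example. Let $\gamma>0$ be the probability that a random walk with step law $q$ never returns to its starting point, and put $\theta=\sigma^2/(2\gamma)$. If $N$ is the set of the six nearest neighbours of the origin, the range and its boundary are
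\[R=\bigcup_{t\ge0}\xi_t,\qquad \partial R=\{x\notin R:(x+N)\cap R\ne\emptyset\}.\]
We write $\bar R$ for the projection of $R$ on the first two coordinates, and define $\partial\bar R\subset\Z^2$ in the same way.

Let $X$ be super-Brownian motion (SBM) with branching rate one and standard Brownian spatial motion, and let $\N_z$ be its canonical measure from $z$. In dimensions $d\le3$ the occupation measure $I=\int_0^\infty X_t\,dt$ has a density $L^x$, the local time. The support $\cR$ of $I$ is the range of $X$. For real $n\ge1$ set
\[X^n_t=\theta n^{-2}\sum_{x\in\xi_{n^2t/\sigma^2}}\delta_{x/n},\qquad I_n=\int_0^\infty X^n_t\,dt .\]
Following Cox, Durrett and Perkins \cite{CDP}, Bramson, Cox and Le Gall \cite[Theorem 4]{BCL} proved the weak convergence
\begin{equation}\label{bcl}
\P(X^n\in\cdot\mid X^n_1\ne0)\Rightarrow\N_0(X\in\cdot\mid X_1\ne0)
\end{equation}
on the Skorokhod space of measure-valued paths. Holmes and Perkins \cite{HP} added the convergence of $R/n$ to $\cR$ in the Hausdorff metric.

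The boundary of $\cR$ is described by the exponents
\[p(2)=2\sqrt2,\qquad p=p(3)=\frac{1+\sqrt{17}}2,\qquad d_f=5-p=\frac{9-\sqrt{17}}2\approx2.44,\]
which first appeared in the work of Abraham and Werner \cite{AW}.

\begin{theorem}[\cite{MP,HMP,Hong}]\label{known}
For $d=2,3$, $\dim(\partial\cR)=d+2-p(d)$ $\N_0$-a.e. For $d=3$ the measures $\lambda^{p-1}L^xe^{-\lambda L^x}dx$ converge in $\N_0$-measure as $\lambda\to\infty$, and a.e.\ along a sequence, to a finite non-zero measure $\cL$ with support $\partial\cR$.
\end{theorem}

The dimension of $\partial\{L>0\}$ is due to Mytnik and Perkins \cite{MP}, that of $\partial\cR$ to Hong, Mytnik and Perkins \cite{HMP}, and the \emph{boundary local time} $\cL$ to Hong \cite{Hong}. One motivation given in \cite{MP} was that this boundary should describe interfaces in the voter model and related particle systems, provided that limits can be interchanged. Neither \eqref{bcl} nor the convergence of $R/n$ justifies the interchange, because both are blind to what happens on the scale of the lattice. We justify it for the voter model on $\Z^3$. Here and below $\sim$ means that the ratio tends to one.

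\begin{theorem}\label{onept}
There are $c_*,\bar c\in(0,\infty)$ such that, as $|x|\to\infty$,
\[\P(x\in\partial R)\sim c_*|x|^{-(1+\sqrt{17})/2}\ \ (x\in\Z^3),\qquad
\P(x\in\partial\bar R)\sim\bar c\,|x|^{-2\sqrt2}\ \ (x\in\Z^2).\]
\end{theorem}

Our main result concerns the measure $\cL_n=n^{-d_f}\sum_{x\in\partial R}\delta_{x/n}$. Finite measures are given the weak topology.

\begin{theorem}\label{main}
There is a $\kappa\in(0,\infty)$ such that
\[\P\big((X^n,\cL_n)\in\cdot\mid X_1^n\ne0\big)\Rightarrow\N_0\big((X,\kappa\cL)\in\cdot\mid X_1\ne0\big).\]
In particular, under this conditioning $n^{-d_f}|\partial R|$ converges in law to a random variable which is a.s.\ positive and finite.
\end{theorem}

\begin{corollary}\label{tail}
There is a $c\in(0,\infty)$ such that $\P(|\partial R|>m)\sim c\,m^{-(9+\sqrt{17})/16}$ as $m\to\infty$.
\end{corollary}

The same exponent has been predicted for a model of aggregation. Particles of unit mass are injected at the origin of $\Z^3$ at rate $\beta\in(0,\infty)$ from time $-\infty$ on. They perform rate one random walks with step law $q$, and merge, adding their masses, when they meet. Let $m_\beta(x)$ be the probability that $x$ holds a particle of mass one at a given time. Krapivsky \cite{Kr} derived the following decay from mean-field rate equations. We prove it for the particle system.

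\begin{theorem}\label{monomer}
There is a $c(\beta)\in(0,\infty)$ such that $m_\beta(x)\sim c(\beta)|x|^{-(1+\sqrt{17})/2}$.
\end{theorem}

We now describe the ideas. The proofs in \cite{MP,HMP,Hong} rest on the equation $\Delta V=V^2$ and on the special Markov property. Both come from the branching property, which the voter model lacks. We use duality instead. The probability that the range hits a set is the stationary density $u$ of coalescing random walks emitted from that set, and $\P(x\in\partial R)$ is a difference of two such densities. Merle \cite{Me} found the leading term, of order $|x|^{-2}$, for the probability of hitting a point. In our difference the leading terms cancel.

We regard the difference as the density $h$ of \emph{tagged} particles, which are killed when they meet the other particles. Proposition~\ref{dens} gives an equation for $h$ whose error is proportional to $h$ itself, up to a stretched exponential term. As in van den Berg and Kesten \cite{BK}, we close the equation by looking back over a mesoscopic time. The new difficulty is that this must be done on an event of polynomially small probability. It can be done because about $r$ particles lie at distance of order $r$ from the source, and their number is exponentially concentrated. The limiting equation is $\Delta h=4|x|^{-2}h$, which $|x|^{-p}$ solves.

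Theorem~\ref{main} is proved by computing moments. Let $\cC$ be the class of non-negative smooth functions of compact support on $\R^3$. For $\psi\in\cC$ put $\psi^x=\psi(\cdot-x)$ and
\[\N^{(n)}=\theta^{-1}n^2\P,\qquad \cL_n^\psi(dx)=e^{-I_n(\psi^x)}\cL_n(dx),\qquad \cL^\psi(dx)=e^{-I(\psi^x)}\cL(dx).\]
Fix a probability density $\varrho\in\cC$ and let $\psi_\eps=\eps^{-3-1/8}\varrho(\cdot/\eps)$. In the next two statements $\phi\ge0$ is continuous with compact support in $\R^3\setminus\{0\}$.

\begin{proposition}\label{first}
There is a $\kappa\in(0,\infty)$ such that for all $\phi$ and all $\varphi,\psi\in\cC$,
\[\N^{(n)}(1-e^{-I_n(\varphi)})\to\N_0(1-e^{-I(\varphi)}),\qquad
\N^{(n)}\big(\cL_n^\psi(\phi)e^{-I_n(\varphi)}\big)\to\kappa\,\N_0\big(\cL^\psi(\phi)e^{-I(\varphi)}\big).\]
\end{proposition}

\begin{proposition}\label{second}
$\displaystyle\limsup_{\eps\downarrow0}\limsup_{n\to\infty}\N^{(n)}\big(\cL_n^{\psi_\eps}(\phi)^2\big)\le\kappa^2\,\N_0\big(\cL(\phi)^2\big)$.
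\end{proposition}

For Proposition~\ref{second} we must decouple two rare types of particles. Concentration of the total count does not suffice, since its fluctuations, $r^{1/2}$, exceed the number $r^{3-p}$ of tagged particles. We use a covariance identity instead (Lemma~\ref{cov}). The weights $e^{-I_n(\psi_\eps^x)}$ cost little in the first moment, and they let us replace a singular source by a smooth one in this step.

Two cases are not covered. For the voter model on $\Z^2$ only about $\log r$ particles lie at distance of order $r$, and our concentration argument fails. For $\partial\bar R$ we obtain only Theorem~\ref{onept}, because the second moment argument needs $|x|^{-p}$ to be locally integrable.

Section~\ref{s:prel} collects the tools, and Section~\ref{s:main} deduces Theorem~\ref{main} and Corollary~\ref{tail} from Theorem~\ref{onept} and the two propositions. The density equation is derived in Section~\ref{s:dens}. It is used in Section~\ref{s:one} to prove Theorems~\ref{onept} and \ref{monomer}, and in Sections~\ref{s:first} and \ref{s:second} to prove the propositions.

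\paragraph{Convention on Constants.} The letters $c,C$ stand for positive constants that may depend on $q$ and on sources and test functions that are held fixed. We write $\se(r)$ for any quantity bounded in absolute value by $C\exp(-cr^{1/8})$, and $\jb x=1+|x|$.

\section{Coalescing Walks and the Boundary Local Time}\label{s:prel}

\subsection{Sources, clusters and negative association}

Let $P_t$ be the semigroup of the rate one walk with step law $q$, and $\cA$ its generator. We use standard estimates (see \cite{LL}) freely. These include the local limit theorem, the Green function bound $C\jb{x-y}^{-1}$, the bound $Ce^{-c\min(\rho^2/t,\rho)}$ on the probability of moving a distance $\rho$ by time $t$, and, for $t/2\le s\le t$,
\begin{equation}\label{rw}
P_t(x,y)\le C(1+t)^{-3/2},\qquad \sum_y|P_t(x,y)-P_s(x',y)|\le C\Big(\frac{|x-x'|}{\sqrt t}+\frac{t-s}t\Big).
\end{equation}
They imply the following \emph{compactness principle}. Suppose $D$ is open, and $|w_r|\le C$ and $|\cA w_r|\le Cr^{-2}$ on $rD$. Then $w_r(r\,\cdot)$ has subsequences converging locally uniformly in $D$ as $r\to\infty$. If $w$ is the limit, then $r^2(\cA w_r)(r\,\cdot)\to\frac{\sigma^2}2\Delta w$ as distributions.

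For each ordered pair $(x,y)$ take an independent Poisson process on $\R$ of rate $q(y-x)$, whose points are \emph{arrows} from $x$ to $y$. Let $\Phi_{s,t}(x)$ be the position at time $t$ of a particle that leaves $x$ at time $s$ and follows the arrows. Then $\xi^z_t=\{x:\Phi_{-t,0}(x)=z\}$ is a voter model started from $\{z\}$. We call its range $R^z$, and call $C_z=\{(x,t):x\in\xi_t^z\}$ the \emph{cluster} of $z$. The clusters partition $\Z^3\times[0,\infty)$. By \cite{BG} and \cite{HP},
\begin{equation}\label{arm}
\P(\xi_t\ne\emptyset)\sim(\gamma t)^{-1},\qquad \P(R\not\subset B(0,r))\le Cr^{-2}.
\end{equation}
A site keeps its opinion for a unit time with probability at least $e^{-1}$, so
\begin{equation}\label{loc}
\P\big(\xi^z_t\not\subset B(z,\rho)\text{ for some }t\le T\big)\le e\int_0^{T+1}\sum_{|x-z|\ge\rho}P_t(x,z)\,dt.
\end{equation}

A \emph{source} is a function $f:\Z^3\to[0,\infty]$. It emits particles at $x$ at the times of a Poisson process of rate $f(x)$, and at all times if $f(x)=\infty$. Different sources emit independently of each other and of the arrows. Let $\eta^f_t$ be the set of positions at time $t$ of the particles emitted during $(-\infty,t]$, and let $\cF_t$ be generated by the arrows and emissions up to time $t$. The source equal to $\infty$ on $A$ and to $0$ elsewhere is written $[A]$, or $[x]$ if $A=\{x\}$. Put $f(C)=\sum_xf(x)\,\mathrm{Leb}\{t:(x,t)\in C\}$, with $\infty\cdot0=0$, and define
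\[u_f(z)=\P(z\in\eta_t^f)=1-\E e^{-f(C_z)},\qquad h_{f,g}(z)=\P(z\in\eta^g_t\setminus\eta^f_t)=u_{f+g}(z)-u_f(z).\]
By translation invariance, $\P(x\in\partial R)=h_{[0],[N]}(-x)$.

Let $\cH_s$ be generated by the arrows in $(-s,0]$, and put $o_s=\Phi_{-s,0}$. Let $D_{s,v,v'}F$ be the change in $F$ when an arrow from $v$ to $v'$ is added at time $-s$. For bounded functions $F,F'$ of the arrows in $(-\infty,0]$, the covariance identity of \cite[Theorem 1.5]{LP} reads
\begin{equation}\label{LP}
\mathrm{Cov}(F,F')=\E\int_0^\infty\sum_{v,v'}q(v'-v)\,\E(D_{s,v,v'}F|\cH_s)\,\E(D_{s,v,v'}F'|\cH_s)\,ds.
\end{equation}
The only effect of the added arrow is to move the set $C_{v,s}=\{(x,t):t\ge s,\ \Phi_{-t,-s}(x)=v\}$ from the cluster of $o_s(v)$ to the cluster of $o_s(v')$.

The next lemma is a form of the correlation inequalities of Arratia \cite{Ar} and van den Berg and Kesten \cite{BK2}.

\begin{lemma}\label{NA}
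(a) Let $A,A'$ be disjoint finite sets. If $F$ and $F'$ are bounded increasing functions of $(C_z)_{z\in A}$ and of $(C_z)_{z\in A'}$ respectively, then $\mathrm{Cov}(F,F')\le0$.

(b) Let $z_1,\dots,z_k$ be distinct. Let $E_i$ be the event that $z_i$ is occupied at time $0$ by a particle started from a given set of space-time points, or emitted by given sources during a given time interval. Then $\P(\cap E_i)\le\prod\P(E_i)$.

(c) If $0\le w\le w_*$ and $m=\sum_yw(y)u_f(y)<\infty$, then
\[\P\Big(\Big|\sum_{y\in\eta_0^f}w(y)-m\Big|>t\Big)\le2\exp\Big(-\frac{t^2}{2w_*(m+t)}\Big).\]
\end{lemma}

\begin{proof}
An added arrow can change both $F$ and $F'$ only if one of $o_s(v),o_s(v')$ is in $A$ and the other is in $A'$. The two changes then have opposite signs, which are determined by $\cH_s$. So \eqref{LP} gives (a). Given the arrows, the emissions in distinct clusters are independent, and the conditional probability of $E_i$ is increasing in $C_{z_i}$. Hence (b) follows from (a) by induction. In the same way, the moment generating function of the sum in (c) is at most that of a sum of independent terms, for both signs of the parameter. The proof of Bernstein's inequality then gives (c).
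\end{proof}

\begin{lemma}\label{lower}
If $f(0)>0$, then $u_f(z)\ge c|z|^{-2}$ for large $|z|$.
\end{lemma}

\begin{proof}
Let $r=|z|$ and $\ell=\int_0^{r^2}1(0\in\xi^z_t)\,dt$. Then $\E\ell\ge c/r$. Splitting at the site $b$ where two walks issued from the origin coalesce gives
\[\E\ell^2\le C\sum_b\jb b^{-1}\jb{b-z}^{-1}\int_0^{r^2}P_t(0,b)\,dt+C/r\le C.\]
For small fixed $\delta$ and large $r$ we get $u_f(z)\ge\E(1-e^{-\delta\ell/r})\ge(c\delta-C\delta^2)r^{-2}$.
\end{proof}

\subsection{Moments of the boundary local time}

For $\varphi\in\cC$ define
\begin{gather*}
V^\varphi(z)=\N_z(1-e^{-I(\varphi)}),\qquad V^{x,\varphi}(z)=\N_z\big(1-1_{\{L^x=0\}}e^{-I(\varphi)}\big),\\
V^x(z)=\N_z(L^x>0)=2|z-x|^{-2},\qquad V^{x_1,x_2}(z)=\N_z(L^{x_1}+L^{x_2}>0).
\end{gather*}
We recall (see \cite{Le,MP}) that $V^\varphi$ on $\R^3$, and $V^{x,\varphi}$ on $\R^3\setminus\{x\}$, solve
\begin{equation}\label{pde}
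\tfrac12\Delta V=\tfrac12V^2-\varphi
\end{equation}
and vanish at infinity. Also $V^\varphi$ is bounded and $0\le V^{x,\varphi}-V^x\le V^\varphi$. The maximum principle, with comparison function $\eps+\eps|z-x|^{-1}$, gives:
\begin{equation}\label{uniq}
\begin{gathered}
\text{if $\Delta D=WD$ off $x$, $W\ge0$, $D(\infty)=0$, and $D(z)=o(|z-x|^{-1})$ as $z\to x$,}\\
\text{then $D=0$.}
\end{gathered}
\end{equation}

Let $B$ be Brownian motion. Let $Y$ solve $dY=dB-pY|Y|^{-2}dt$ under $\hat P_y$, from $y$ until its a.s.\ finite hitting time $\tau_0$ of $0$. Put
\begin{align*}
\cG^Wk(z)&=E_z\int_0^\infty k(B_t)\,e^{-\int_0^tW(B_s)ds}\,dt,\\
U[x,W](z)&=|z-x|^{-p}\,\hat E_{z-x}\exp\Big(-\int_0^{\tau_0}(W-V^x)(x+Y_s)\,ds\Big),
\end{align*}
and $U^{x,\varphi}=U[x,V^{x,\varphi}]$. Hong \cite[Sections 1.2 and 3]{Hong} proved that, for a constant $K_0>0$,
\begin{gather}
\lambda^{p-1}\N_0(L^xe^{-\lambda L^x})\to K_0|x|^{-p},\qquad \N_0(\cL(dx))=K_0|x|^{-p}dx,\label{H1}\\
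\N_0(\cL(\phi)^2)=K_0^2\iint\phi(x_1)\phi(x_2)\,\cG^{W}\big(U[x_1,W]\,U[x_2,W]\big)(0)\,dx_1dx_2,\label{H2}
\end{gather}
where $W=V^{x_1,x_2}$ in \eqref{H2}. This second moment is finite for our $\phi$. We need a weighted version of \eqref{H1}, which is proved in the Appendix.

\begin{lemma}\label{cont}
(a) $U^{x,\varphi}$ is the unique solution of $\frac12\Delta U=V^{x,\varphi}U$ on $\R^3\setminus\{x\}$ with $0\le|z-x|^{-p}-U(z)\le C|z-x|^{2-p}$ for some $C$.

(b) $\N_0\big(\cL^\psi(\phi)e^{-I(\varphi)}\big)=K_0\int\phi(x)\,U^{x,\varphi+\psi^x}(0)\,dx$.
\end{lemma}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{tail}}\label{s:main}

In this section we assume Theorem~\ref{onept} and Propositions~\ref{first} and \ref{second}.

Let $\mathcal D$ be the linear span of the functions $\nu\mapsto1-e^{-\nu(\varphi)}$, $\varphi\in\cC$. It is an algebra. By a monotone class argument, $\{\Psi(I):\Psi\in\mathcal D\}$ is dense among the $\sigma(I)$-measurable elements of $L^2(\N_0)$. These include $\cL(\phi)$ for $\phi$ as in Proposition~\ref{first}.

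Away from the origin $L$ is locally H\"older continuous of index $1/4$ (\cite{Su}; see also \cite[Section 2]{MP}), and it vanishes on $\partial\cR$. So $I(\psi_\eps^x)\to0$ for $\cL$-a.e.\ $x$. Hence $\cL^{\psi_\eps}(\phi)\to\cL(\phi)$ in $L^1(\N_0)$ and in $L^2(\N_0)$. For $\Psi\in\mathcal D$, expand the square and apply the two propositions to get
\begin{align*}
\limsup_{\eps\downarrow0}\limsup_n\N^{(n)}\big((\cL_n^{\psi_\eps}(\phi)-\Psi(I_n))^2\big)&\le\N_0\big((\kappa\cL(\phi)-\Psi(I))^2\big),\\
\lim_{\eps\downarrow0}\lim_n\N^{(n)}\big(\cL_n(\phi)-\cL_n^{\psi_\eps}(\phi)\big)&=0.
\end{align*}
The integrand in the second line is non-negative. By Markov's inequality, for each $\delta>0$ there is a $\Psi\in\mathcal D$ with
\begin{equation}\label{approx}
\N_0\big(|\kappa\cL(\phi)-\Psi(I)|>\delta\big)<\delta,\qquad
\limsup_n\N^{(n)}\big(|\cL_n(\phi)-\Psi(I_n)|>\delta\big)<\delta.
\end{equation}
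Theorem~\ref{onept} and \eqref{arm} give
\[\limsup_n\N^{(n)}\big(\cL_n(B(0,\rho))\big)\le C\rho^{3-p},\qquad \limsup_n\N^{(n)}\big(\cL_n(B(0,\rho)^c)>0\big)\le C\rho^{-2}.\]
The same bounds hold for $\cL$ under $\N_0$. Since $p<3$, \eqref{approx} extends to all bounded continuous $\phi\ge0$.

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{arm}, $\P(\cdot\mid X_1^n\ne0)\le C\N^{(n)}$, and the conditional probability that $X^n_t\ne0$ is at most $C/t$. So \eqref{bcl} implies the joint convergence of $(X^n,I_n)$ to $(X,I)$. Each $\Psi\in\mathcal D$ is continuous. Therefore \eqref{approx} gives the joint convergence of $(X^n,\cL_n(\phi_1),\dots,\cL_n(\phi_k))$ for all bounded continuous $\phi_i\ge0$. This is the asserted convergence. The last statement follows because $0<\cL(1)<\infty$ a.e.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tail}]
For $\Psi\in\mathcal D$, Proposition~\ref{first} gives $\N^{(n)}(\Psi(I_n)^j)\to\N_0(\Psi(I)^j)$ for all $j\ge1$. As $\Psi$ is bounded, the law of $\Psi(I_n)$ under $\N^{(n)}$ converges vaguely on $\R\setminus\{0\}$ to that of $\Psi(I)$. Scaling in Theorem~\ref{known} gives $\N_0(\kappa\cL(1)>t)=ct^{-2/d_f}$. Here $c>0$, and $c<\infty$ by \eqref{approx}. Now \eqref{approx} with $\phi=1$ shows that $n^2\P(|\partial R|>n^{d_f})\to\theta c$. Finally, $2/d_f=(9+\sqrt{17})/16$.
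\end{proof}

\section{An Equation for the Density of Tagged Particles}\label{s:dens}

Let $f,g$ be sources, $\eta=\eta^f$ and $\zeta=\eta^f\cup\eta^g$. We consider two kinds of tagged set $a_t$.
\begin{itemize}
\item[(I)] $a_t=\eta_t^g\setminus\eta_t^f$.
\item[(II)] $g=0$, a site $w$ and an event $E\in\cF_0$ are given, and for $t\ge0$ the set $a_t$ is $\{\Phi_{0,t}(w)\}\setminus\eta_t^f$ on $E$ and is empty off $E$.
\end{itemize}
Put $h_t(x)=\P(x\in a_t)$. In case (I), $h_t=h_{f,g}$ for all $t$.

\begin{proposition}\label{dens}
Let $r\ge1$, and in case (II) let $t_0\ge2r^{7/4}$. Assume that on $B(x_0,r)$,
\[f+g\le Kr^{-4},\quad u_{f+g}\le Kr^{-2},\quad g\le Mr^{-2},\quad h_t\le M\ \text{ for }t\in[t_0-2r^{7/4},t_0].\]
Then at the point $(t_0,x_0)$,
\[\partial_th=\cA h-\gamma(u_f+u_{f+g})h+g+O(Mr^{-2-1/16})+\se(r).\]
The implied constants depend only on $K$ and $q$.
\end{proposition}

\begin{proof}
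We may take $r$ large. Put $T=r^{3/2}$ and $S=r^{7/4}$. Within time $2S$, neither a walk nor, by \eqref{loc}, a cluster travels a distance $r/10$, except with probability $\se(r)$. We use this without further comment. Let $\eta'$ stand for either $\eta$ or $\zeta$, and $u'$ for its density.

\medskip\noindent\emph{Step 1: upper bounds.} Apply Lemma~\ref{NA}(c) with $w=P_{T'}(y,\cdot)$, where $T/2\le T'\le T$ and $y\in B(x_0,3r/4)$. Then $w_*\le Cr^{-9/4}$ and $m\le Cr^{-2}$, so for every $t$,
\begin{equation}\label{conc}
\P\big(|P_{T'}1_{\eta'_t}(y)-P_{T'}u'(y)|>r^{-2-1/16}\big)\le\se(r).
\end{equation}
We claim that for $k=1,2$, distinct $x,y_1,\dots,y_k\in B(x_0,3r/4)$ and $t\in[t_0-S,t_0]$,
\begin{equation}\label{apriori}
\P(x\in a_t;\ y_1,\dots,y_k\in\zeta_t)\le CMr^{-2k}+\se(r).
\end{equation}
Condition on $\cF_{t-T}$. If $x\in a_t$, then $x$ is reached by a particle of $a_{t-T}$ or by one emitted by $g$ after time $t-T$. This has conditional probability at most $P_T1_{a_{t-T}}(x)+TMr^{-2}+\se(r)$, whose mean is at most $CM+\se(r)$. The conditional probability that $y_i\in\zeta_t$ is at most $P_T1_{\zeta_{t-T}}(y_i)+KTr^{-4}+\se(r)$. By \eqref{conc} this is at most $Cr^{-2}$ outside an event of probability $\se(r)$. Lemma~\ref{NA}(b) now gives \eqref{apriori}.

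\medskip\noindent\emph{Step 2: regularity.} Listing the transitions at $x\in B(x_0,r/2)$ gives the exact equation
\begin{equation}\label{one}
\begin{aligned}
\partial_th(x)=\cA h(x)&-\sum_yq(y-x)\big[\P(x\in a,y\in\zeta)+\P(y\in a,x\in\eta)\big]\\
&-f(x)h(x)+g(x)\P(x\notin\zeta).
\end{aligned}
\end{equation}
By \eqref{apriori}, $|\partial_th-\cA h|\le CMr^{-2}+\se(r)$ for $t\in[t_0-S,t_0]$. Hence, for $t\in[t_0-T,t_0]$ and $x\in B(x_0,r/4)$,
\[h_t(x)=P_{t-t_0+S}\,h_{t_0-S}(x)+O(MSr^{-2})+\se(r).\]
Together with \eqref{rw} this gives
\[|h_t(x)-h_{t_0}(x_0)|\le CM\big(r^{-1/4}+|x-x_0|r^{-7/8}\big)+\se(r).\]
The same bound holds for $u'$ with $M=Kr^{-2}$, since $u'$ is itself a density of kind (I) with no killing source. A walk has mean displacement $O(r^{3/4})$ in time $T$. So for $|x-x_0|\le r^{3/4}$,
\begin{equation}\label{reg}
P_{T-r}h_{t_0-T}(x)=h_{t_0}(x_0)+O(Mr^{-1/8})+\se(r),\quad P_{T-r}u'(x)=u'(x_0)+O(r^{-2-1/8}).
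\end{equation}

\medskip\noindent\emph{Step 3: the pair equation.} Put $H_t(x,y)=\P(x\in a_t,y\in\eta'_t)$ for $x\ne y$, and $H_t(x,x)=0$. Call a site occupied if it lies in $\zeta\cup a$. For distinct $x,y\in B(x_0,r/2)$, the indicator $1(x\in a,y\in\eta')$ changes in the following ways.
\begin{itemize}
\item An arrow out of $x$ or out of $y$ sets it to $0$.
\item An arrow from $v\notin\{x,y\}$ to $x$ adds $1(v\in a,y\in\eta')$ to it, unless $v$ and $x$ are both occupied.
\item An arrow from $v\notin\{x,y\}$ to $y$ adds $1(x\in a,v\in\eta')$ to it, unless $v$ and $y$ are both occupied.
\item Emissions at $x$ or $y$ change it at expected rate $O(Mr^{-4})$.
\end{itemize}
The two exceptions matter only if one of $v,x,y$ is in $a$ and the other two are in $\zeta$. So by \eqref{apriori} with $k=2$, off the diagonal,
\[\partial_tH=(\cA_x+\cA_y)H+O(Mr^{-4})+\se(r).\]

Now let $x\ne y$ be within a bounded distance of $x_0$. Let $Z,Z'$ be independent walks from $x,y$, and let $\tau$ be their meeting time. Dynkin's formula gives
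\[H_{t_0}(x,y)=E\big(H_{t_0-T}(Z_T,Z_T');\tau>T\big)+O(Mr^{-5/2})+\se(r).\]
We have $P(r<\tau<\infty)\le Cr^{-1/2}$, and $H\le CMr^{-2}+\se(r)$ by \eqref{apriori}. So $\{\tau>T\}$ may be replaced by $\{\tau>r\}$ with the same error. Given $(Z_r,Z_r')=(x',y')$, with both points in $B(x_0,r^{3/4})$, the mean of $H_{t_0-T}(Z_T,Z'_T)$ is
\[\E\big(P_{T-r}1_{a_{t_0-T}}(x')\,P_{T-r}1_{\eta'_{t_0-T}}(y')\big)+O(MT^{-3/2})+\se(r).\]
The error terms account for the diagonal. By \eqref{conc} and \eqref{reg}, this equals $h_{t_0}(x_0)u'(x_0)+O(Mr^{-2-1/16})+\se(r)$. Therefore
\[H_{t_0}(x,y)=P(\tau=\infty)\,h_{t_0}(x_0)\,u'(x_0)+O(Mr^{-2-1/16})+\se(r).\]
Insert this in \eqref{one} at $x=x_0$. The average of $P(\tau=\infty)$ over $y-x$ with weights $q$ is $\gamma$. The last two terms of \eqref{one} sum to $g(x_0)+O(Mr^{-4})$. This completes the proof.
\end{proof}

\section{Proof of Theorems~\ref{onept} and~\ref{monomer}}\label{s:one}

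Fix $k\in\{2,3\}$. In Section~\ref{s:bar} and in the proof of Theorem~\ref{onept}, $|x|$ is the norm of the first $k$ coordinates of $x$, and $p=p(k)$. Sources depend only on these coordinates and vanish for large $|x|$, so $u_f$ and $h_{f,g}$ are functions on $\Z^k$. By \eqref{arm} they are $O(|x|^{-2})$, and Proposition~\ref{dens} applies with $x_0=x$ and $r=|x|/4$ when $|x|$ is large.

\subsection{Barriers}\label{s:bar}

Put $\Lambda=(4-k)\sigma^2/\gamma$ and $\cB=\cA-2\gamma\Lambda|x|^{-2}$. Taylor's formula gives
\begin{equation}\label{taylor}
\cA|x|^{-\beta}=\tfrac{\sigma^2}2\beta(\beta+2-k)|x|^{-\beta-2}+O(|x|^{-\beta-4}),
\end{equation}
and $p$ is the positive root of $\beta(\beta+2-k)=4(4-k)$. Let $b_{\rho,\delta}(x)=2\rho^{-\delta}|x|^{-p}-|x|^{-p-\delta}$. For $0<\beta<p$, $0<\delta<1$ and $|x|>\rho$, with $\rho$ large,
\begin{equation}\label{barr}
\cB|x|^{-\beta}\le-c|x|^{-\beta-2},\qquad \cB|x|^{-p}=O(|x|^{-p-4}),\qquad \cB b_{\rho,\delta}\le-c|x|^{-p-\delta-2}.
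\end{equation}
Let $S_\rho=\{x:\rho-r_q<|x|\le\rho\}$, where $r_q$ is the range of $q$. On $S_\rho$ we have $b_{\rho,\delta}\ge c\rho^{-p-\delta}$. We use the \emph{comparison principle}: if $W>0$, $(\cA-W)w\ge0$ on $\{|x|>\rho\}$, $w\le0$ on $S_\rho$, and $w\to0$ at infinity, then $w\le0$ on $\{|x|>\rho\}$.

\begin{lemma}\label{urate}
If $f\ne0$, then $u_f(x)=\Lambda|x|^{-2}+O(|x|^{-2-\delta})$ for some $\delta>0$.
\end{lemma}

\begin{proof}
Proposition~\ref{dens} for the pair $(0,f)$ gives $\cA u_f=\gamma u_f^2+O(|x|^{-4-1/16})$. By \eqref{taylor}, $w=u_f-\Lambda|x|^{-2}$ satisfies
\[(\cA-W)w=O(|x|^{-4-1/16}),\qquad W=\gamma(u_f+\Lambda|x|^{-2}).\]
By Lemma~\ref{lower}, $W\ge((4-k)\sigma^2+c)|x|^{-2}$. So for small $\delta$ and large $|x|$, \eqref{taylor} gives $(\cA-W)|x|^{-2-\delta}\le-c|x|^{-4-\delta}$. Compare $\pm w$ with $C|x|^{-2-\delta}$.
\end{proof}

\begin{proposition}\label{dich}
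Let $f\ne0$ and $h=h_{f,g}$. Either $h$ decays faster than every power of $|x|$, or $h(x)\sim c|x|^{-p}$ for some $c\in(0,\infty)$.
\end{proposition}

\begin{proof}
Proposition~\ref{dens} and Lemma~\ref{urate} give, for all small $\delta>0$,
\begin{equation}\label{Bh}
|\cB h(x)|\le C|x|^{-2-\delta}\sup_{B(x,|x|/4)}h+\se(|x|).
\end{equation}
Choose $\delta$ so that $(p-2)/\delta$ is not an integer. Suppose $h=O(|x|^{-\beta})$ with $\beta<p$; this holds for $\beta=2$. If $\beta+\delta<p$, comparison with $C|x|^{-\beta-\delta}$ gives $h=O(|x|^{-\beta-\delta})$. If $\beta+\delta>p$, comparison with $Cb_{\rho,\beta+\delta-p}$ gives $h=O(|x|^{-p})$. After finitely many steps we find that
\[M(\rho)=\sup_{|x|>\rho}|x|^ph(x)<\infty.\]
Let $m^+(\rho)$ and $m^-(\rho)$ be the maximum and minimum of $|x|^ph$ on $S_\rho$. Compare $h$ with $m^\pm(\rho)|x|^{-p}\pm C(M(\rho/2)+\se(\rho))b_{\rho,\delta}$. By \eqref{barr} and \eqref{Bh}, for $|x|>\rho$,
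\begin{equation}\label{sand}
m^-(\rho)-e(\rho)\le|x|^ph(x)\le m^+(\rho)+e(\rho),\qquad e(\rho)=C\rho^{-\delta}M(\rho/2)+\se(\rho).
\end{equation}

Suppose $h$ does not decay faster than every power. Then $8^{jK}M(8^j)$ is unbounded for some $K$. Its record values give a sequence $\rho_j\to\infty$ with
\begin{equation}\label{doub}
M(\rho_j/8)\le8^KM(\rho_j),\qquad M(\rho_j)\ge\rho_j^{-K}.
\end{equation}
Along any such sequence $e(\rho_j)=o(M(\rho_j))$. By \eqref{Bh} and the compactness principle, a subsequence of $\rho_j^ph(\rho_j\,\cdot)/M(\rho_j)$ converges locally uniformly on $\{|y|>1/4\}$. The limit is a solution $H\ge0$ of
\[\Delta H=4(4-k)|y|^{-2}H.\]
The upper bound in \eqref{sand} shows that $H\ge1$ at some point of the unit sphere. By the strong maximum principle $H>0$. So $m^-(\rho_j)\ge cM(\rho_j)$ along the subsequence, and the lower bound in \eqref{sand} gives $\liminf|x|^ph(x)>0$.

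Thus $M(\rho)$ decreases to a positive limit, and every sequence $\rho_j\to\infty$ eventually satisfies \eqref{doub}. Every limit $H$ now satisfies $H\le|y|^{-p}$, with equality at a point of the unit sphere. Both sides solve the same equation, so $H=|y|^{-p}$ by the strong maximum principle. Hence $|x|^ph(x)\to\lim_\rho M(\rho)$.
\end{proof}

\subsection{Positivity of the constants}

\begin{proof}[Proof of Theorem~\ref{onept}]
Let $f$ and $g$ be infinite on $\{|x|=0\}$ and on $\{|x|=1\}$ respectively, and zero elsewhere. Then $h_{f,g}(-x)$ is the probability in the theorem. If $e$ is the first unit vector, then $h_{f,g}(z)\ge u_f(z-e)-u_f(z)$. Hence
\[\sum_{m>m_0}h_{f,g}(me)\ge u_f(m_0e)\ge cm_0^{-2}.\]
This excludes the first alternative in Proposition~\ref{dich}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{monomer}]
Let $\ell_z=\int_0^\infty1(0\in\xi_t^z)\,dt$. Given the arrows, the mass at $z$ is Poisson with mean $\beta\ell_z$, so $m_\beta(z)=\E(\beta\ell_ze^{-\beta\ell_z})$. Consider the functions
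\[\lambda\mapsto|z|^p\,\E(e^{-\beta\ell_z}-e^{-\lambda\ell_z}),\qquad \mathrm{Re}\,\lambda>0.\]
By Proposition~\ref{dich} they converge as $|z|\to\infty$ for each real $\lambda>0$. They are locally bounded, since $|e^{-\beta t}-e^{-\lambda t}|\le C(e^{-\beta_0t}-e^{-2\beta_0t})$ for $\lambda$ in a compact set and small $\beta_0$. By Vitali's theorem their derivatives at $\beta$ converge, so $|z|^pm_\beta(z)$ has a finite limit.

Also $m_\beta\ge h_{f,f}$ for $f=\beta1_{\{0\}}$. By Proposition~\ref{dich} it remains to bound $h_{f,f}$ from below by a power of $|z|$ along a sequence. Let $Q$ be the support of $q$, and let $\tau$ be the first time $\xi^z$ meets $Q$. For $e\in Q$,
\[\P(\tau<\infty,0\notin R^z)\ge u_{[0]}(z-e)-u_{[0]}(z).\]
By telescoping as above, this is at least $|z|^{-4}$ for infinitely many $z=me$.

At time $\tau$ exactly one site $y\in Q$ has opinion $1$. Put $\eps=|z|^{-5}$, and consider the updates of the voter model during $(\tau,\tau+\eps]$ that involve a site of $Q\cup\{0\}$. Let $E_0$ be the event that there are none. Let $E_1$ be the event that there are exactly two: $0$ copies $y$ in the first third of the interval, and $0$ copies $-y$ in the last third. On $E_0$ and on $E_1$, $\xi^z_{\tau+\eps}$ is the same function of $\xi^z_\tau$ and the other updates. Given the past at $\tau$, $E_1$ has probability at least $c\eps^2$, and $E_0^c$ has probability at most $C\eps$. Therefore
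\[\P(\eps/3\le\ell_z\le\eps)\ge c\eps^2(|z|^{-4}-C\eps),\]
and $h_{f,f}(z)\ge c|z|^{-19}$ along our sequence.
\end{proof}

\section{Proof of Proposition~\ref{first}}\label{s:first}

From now on $k=3$, so $\Lambda=2\theta$. Let $\varphi_n,\varphi\in\cC$ have supports in a fixed ball, with $\varphi_n\to\varphi$ uniformly. Put
\begin{equation}\label{fn}
f_n(x)=\sigma^2\theta n^{-4}\varphi_n(x/n),\qquad\text{so that}\quad f_n(C_0)=I_n(\varphi_n).
\end{equation}
The Green function bound and \eqref{arm} give
\begin{equation}\label{soft}
u_{f_n}(x)\le C(n+|x|)^{-2}.
\end{equation}

\begin{lemma}\label{macro}
Locally uniformly in $y\in\R^3$ for (a), and in $y\ne0$ for (b) and (c):
\begin{itemize}
\item[(a)] $n^2u_{f_n}(ny)\to\theta V^\varphi(y)$;
\item[(b)] $n^2u_{[0]+f_n}(ny)\to\theta V^{0,\varphi}(y)$;
\item[(c)] $n^ph_{[0]+f_n,[N]}(ny)\to c_*U^{0,\varphi}(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
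For (a) and (b), use Proposition~\ref{dens} with $r$ a multiple of $n$, and the compactness principle. Since $\gamma\theta=\sigma^2/2$, every subsequential limit has the form $\theta V$, where $V$ solves \eqref{pde} and vanishes at infinity. In (a), $V$ is bounded. In (b), $V(y)-2|y|^{-2}$ is bounded, by Lemma~\ref{urate}, \eqref{soft} and the inequalities $u_{[0]}\le u_{[0]+f_n}\le u_{[0]}+u_{f_n}$. Now apply \eqref{uniq} to the difference of $V$ and the claimed limit.

For (c), put $h=h_{[0],[N]}$ and $h_n=h_{[0]+f_n,[N]}$. Then $0\le h-h_n\le u_{f_n}$ and $h\le C\jb x^{-p}$. Proposition~\ref{dens} applies to $h_n$ with $r=|x|/4$, uniformly in $n$, because $f_n\le C\jb x^{-4}$. With Lemma~\ref{urate}, \eqref{Bh} and \eqref{soft} it gives, for large $|x|$,
\[|\cB(h-h_n)|\le C\big(|x|^{-p-2-\delta}+n^{-2}|x|^{-p}\big).\]
Take $\rho=\sqrt n$. On $S_\rho$ we have $h-h_n\le Cn^{-2}\le Cb_{\rho,\delta}$. By \eqref{barr} and comparison,
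\[0\le h-h_n\le C\big(b_{\rho,\delta}+n^{-2}|x|^{2-p}\big)\quad\text{for }|x|>\sqrt n.\]
So every subsequential limit $H$ of $n^ph_n(n\,\cdot)$ satisfies $0\le c_*|y|^{-p}-H(y)\le C|y|^{2-p}$. By Proposition~\ref{dens} and (b), it solves $\frac12\Delta H=V^{0,\varphi}H$ off the origin. Lemma~\ref{cont}(a) identifies it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{first}]
The first limit is Lemma~\ref{macro}(a) at $y=0$. For the second, let $f_{n,x}$ be the source \eqref{fn} built from $\varphi(\cdot+x/n)+\psi$. By translation invariance and $2-d_f=p-3$,
\[\N^{(n)}\big(\cL_n^\psi(\phi)e^{-I_n(\varphi)}\big)=\theta^{-1}n^{-3}\sum_x\phi(x/n)\,n^p\,h_{[0]+f_{n,x},[N]}(-x).\]
By Lemma~\ref{macro}(c) and bounded convergence, this tends to $\theta^{-1}c_*\int\phi(x)U^{x,\varphi+\psi^x}(0)\,dx$. Lemma~\ref{cont}(b) gives the result, with
\begin{equation}\label{kappa}
\kappa=c_*/(\theta K_0).\qedhere
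\end{equation}
\end{proof}

\section{Proof of Proposition~\ref{second}}\label{s:second}

Fix $\phi$ and $\psi\in\cC$. Let $x_1=0$, and let $x_2\in\Z^3$ satisfy $|x_2|\le Cn$. Let $f_n$ be given by \eqref{fn} with $\varphi_n=\psi+\psi^{x_2/n}$. For $i=1,2$ put
\[a^i=\eta^{[x_i+N]}\setminus(\eta^{[x_i]}\cup\eta^{f_n}),\qquad h_i(v)=\P(v\in a^i),\qquad u_i=u_{[x_i]+f_n}.\]
The two tagged sets share the smooth source $f_n$, but $a^1$ is not killed by $[x_2]$, nor $a^2$ by $[x_1]$. By Theorem~\ref{onept}, \eqref{arm} and \eqref{soft},
\begin{equation}\label{hu}
h_i(v)\le C\jb{v-x_i}^{-p},\qquad u_i(v)+u_{[x_i+N]}(v)\le C\jb{v-x_i}^{-2}.
\end{equation}
Let $\omega_n(y)=\phi(-y)\phi(x_2/n-y)$. Translation invariance gives
\begin{equation}\label{J}
\N^{(n)}\big(\cL_n^\psi(\phi)^2\big)=\theta^{-1}n^{-3}\sum_{x_2}n^{2p-5}J_n(x_2),\qquad J_n(x_2)=\sum_z\omega_n(z/n)\,\P(z\in a^1\cap a^2).
\end{equation}
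Only $|x_2|\le Cn$ contributes to the sum.

\subsection{Decoupling two rare types}

For $x\ne y$ let $\Gamma(x,y)=\P(x\in a^1,y\in a^2)-h_1(x)h_2(y)$.

\begin{lemma}\label{cov}
$\displaystyle\sup_{e\ne0}\sum_x\Gamma(x,x+e)^+\le C\jb{x_2}^{-p}\log(2+|x_2|)$.
\end{lemma}

This is of smaller order than $\sum_xh_1(x)h_2(x)$, for which \eqref{hu} gives the bound $C\jb{x_2}^{3-2p}$.

\begin{proof}
For a space-time set $C$ let
\[F_i'(C)=e^{-([x_i]+f_n)(C)},\qquad F_i''(C)=F_i'(C)\,e^{-[x_i+N](C)},\qquad F_i=F_i'-F_i''.\]
Put $z_1=x$ and $z_2=y$. Then $\Gamma(x,y)=\mathrm{Cov}(F_1(C_{z_1}),F_2(C_{z_2}))$. The functions $F_i'$ and $F_i''$ are multiplicative over disjoint sets. So for disjoint $C$ and $C'$,
\begin{equation}\label{incr}
F_i(C\cup C')-F_i(C)=F_i''(C)F_i(C')-F_i(C)\big(1-F_i'(C')\big).
\end{equation}

We apply \eqref{LP}. An added arrow from $v$ to $v'$ changes both clusters only on the event $O=\{\{o_s(v),o_s(v')\}=\{x,y\}\}\in\cH_s$. On $O$ one cluster gains $C_{v,s}$ and the other loses it. In either case the change in $F_i(C_{z_i})$ is, up to sign, \eqref{incr} with $C=C_{z_i}\setminus C_{v,s}$ and $C'=C_{v,s}$. The signs for $i=1$ and $i=2$ are opposite.

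Let $A_i$ be the event that $C_{z_i}$ visits $x_i+N$. Given $\cH_s$, the first term on the right of \eqref{incr} has mean at most $\E F_i(C_{v,s})=h_i(v)$. The second is at most $1(C\text{ visits }x_i+N)(1-F_i'(C'))$. By Lemma~\ref{NA}(a), applied to the arrows before time $-s$, its conditional mean is at most $u_i(v)\P(A_i|\cH_s)$. Because the signs are opposite, only the two cross terms contribute positively to \eqref{LP}. Thus
\begin{equation}\label{G1}
\Gamma(x,y)\le\sum_{i=1}^2\int_0^\infty\sum_{v,v'}q(v'-v)\,h_{3-i}(v)\,u_i(v)\,\P(O\cap A_i)\,ds.
\end{equation}
Lemma~\ref{NA}(a) and \eqref{rw} give
\[\P(O\cap A_i)\le C(1+s)^{-3/2}\sum_{w\in\{v,v'\}}\P\big(o_s(w)=z_i,\ A_i\big).\]

Now put $y=x+e$ and sum over $x$. The last probability sums to the probability that the walk from $(w,-s)$ meets $\eta^{[x_i+N]}$ by time $0$. The walk does so either at its start, or through an arrow between its position $b$ and a site $b'\in\eta^{[x_i+N]}$. By Lemma~\ref{NA}(b), after time $t$ the walk is at $b$ and $b'$ is so occupied with probability at most $P_t(w,b)u_{[x_i+N]}(b')$. Put $\rho=\jb{v-x_i}$. By \eqref{hu} and the bound $P_t\jb\cdot^{-2}(x)\le C(\jb x^2+t)^{-1}$, the meeting probability is at most
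\[C\rho^{-2}+C\int_0^s(\rho^2+t)^{-1}dt.\]
Its integral against $(1+s)^{-3/2}ds$ is at most $C/\rho$. By \eqref{G1} and \eqref{hu},
\[\sum_x\Gamma(x,x+e)^+\le C\sum_{i=1}^2\sum_v\jb{v-x_{3-i}}^{-p}\jb{v-x_i}^{-3}.\]
Since $0<p<3$, the right side is at most $C\jb{x_2}^{-p}\log(2+|x_2|)$.
\end{proof}

\subsection{The merged particle}

Suppose $|x_2|>2$, so that $x_1+N$ and $x_2+N$ are disjoint. If $z\in a^1_0\cap a_0^2$, then particles emitted from these two sets merged at some arrow, from $y$ to $w$ say, and went on to $z$. (If one was emitted on top of the other, take the arrow by which the older one entered that site.) Just before this arrow, the event
\[E_{w,y}=\{w\in a^1,y\in a^2\}\cup\{w\in a^2,y\in a^1\}\]
held. On this event the arrow does not affect $\eta^{f_n}$. The Mecke formula and stationarity give
\begin{equation}\label{mecke}
J_n(x_2)\le\sum_{w,y}q(y-w)\int_0^\infty\sum_z\omega_n(z/n)\,\P\big(E_{w,y},\ \Phi_{0,t}(w)=z\notin\eta_t^{f_n}\big)\,dt,
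\end{equation}
where $E_{w,y}$ now refers to time $0$. Put $s_n(w)=\sum_yq(y-w)\P(E_{w,y})$. If we drop the condition $z\notin\eta^{f_n}_t$, the integral in \eqref{mecke} is at most $Cn^2\P(E_{w,y})$. By Lemma~\ref{cov} and \eqref{hu},
\begin{equation}\label{dom}
J_n(x_2)\le Cn^2\sum_ws_n(w)\le Cn^2\jb{x_2}^{3-2p}.
\end{equation}
The final bound also holds for $|x_2|\le2$, since Theorem~\ref{onept} gives $J_n\le Cn^{3-p}$.

Now let $x_2=x_2(n)$ satisfy $x_2/n\to y_2\ne0$. Then $\varphi_n\to\varphi=\psi+\psi^{y_2}$ and $\omega_n\to\omega=\phi(-\,\cdot)\phi(y_2-\cdot)$ uniformly.

\begin{lemma}\label{para}
For each $K$, uniformly in $E\in\cF_0$ and $|w|\le Kn$,
\[\int_0^\infty\sum_z\omega_n(z/n)\,\P\big(E,\Phi_{0,t}(w)=z\notin\eta_t^{f_n}\big)\,dt\le n^2\P(E)\big(\sigma^{-2}\cG^{V^\varphi}\omega(w/n)+o(1)\big)+Cn^{-8}.\]
\end{lemma}

\begin{proof}
The left side is at most $Cn^2\P(E)$. So it suffices to treat sequences $E_n,w_n$ with $\P(E_n)\ge n^{-10}$ and $w_n/n\to y_0$. Let $h_t$ be the density of kind (II), and put
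\[\mu_n(s,y)=n^3h_{n^2s/\sigma^2}(ny)/\P(E_n).\]
Since $h_t\le\P(E_n)P_t(w_n,\cdot)$, a subsequence of $\mu_n$ converges weakly to a function $\mu$ that is dominated by the Brownian density from $y_0$.

Apply Proposition~\ref{dens} with $r=n$ and $M=C\P(E_n)n^{-3}$, for $s$ bounded away from $0$. With Lemma~\ref{macro}(a) it shows that
\[\partial_s\mu=\tfrac12\Delta\mu-V^\varphi\mu\quad\text{on }(0,\infty)\times\R^3\]
as distributions. Use the Feynman--Kac formula from time $s_0$, and let $s_0\downarrow0$. This shows that $\mu$ is at most the density of Brownian motion from $y_0$ killed at rate $V^\varphi$. The times $s<\delta$ and $s>1/\delta$ contribute at most $C\sqrt\delta\,n^2\P(E_n)$ to the integral, by \eqref{rw}. The lemma follows.
\end{proof}

\begin{lemma}\label{Jlim}
$\displaystyle\limsup_nn^{2p-5}J_n(x_2)\le\theta^{-1}c_*^2\int U^{0,\varphi}(y)\,U^{y_2,\varphi}(y)\,\cG^{V^\varphi}\omega(y)\,dy$.
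\end{lemma}

\begin{proof}
Let $D_\delta=\{y:|y|\le1/\delta,\ |y|\ge\delta,\ |y-y_2|\ge\delta\}$. By Lemma~\ref{cov} and \eqref{hu},
\[\limsup_nn^{2p-3}\sum_{w\notin nD_\delta}s_n(w)\le C(\delta^{3-p}+\delta^{2p-3}).\]
So these $w$ contribute a negligible amount to \eqref{mecke} as $\delta\downarrow0$.

Let $w\in nD_\delta$ and $q(y-w)>0$, and look back over a fixed time $T$. Let $Q_T$ be the transition function of two independent walks killed when they meet. It is symmetric. By \eqref{loc}, the cluster of $w$ or $y$ reaches $x_i+N$ within time $T$ only with probability $\se(n)$. Hence
\[\P(w\in a^1,y\in a^2)\le\sum_{w'\ne y'}Q_T\big((w,y),(w',y')\big)\big[h_1(w')h_2(y')+\Gamma(w',y')^+\big]+\se(n).\]
Sum the terms involving $\Gamma$ over $w$, with $y-w$ fixed. By translation invariance of $Q_T$ and Lemma~\ref{cov}, the total is $O(n^{-p}\log n)=o(n^{3-2p})$. The terms involving $h_1h_2$ are evaluated by Lemma~\ref{macro}(c). The same applies with the two types exchanged.

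Let $\gamma_T$ be the average, over $y-w$ with weights $q$, of the probability that the two walks do not meet by time $T$. We have shown that, uniformly on $nD_\delta$,
\[s_n(w)\le n^{-2p}\big(2\gamma_Tc_*^2\,U^{0,\varphi}U^{y_2,\varphi}(w/n)+o(1)\big)+\tilde s_n(w),\qquad \sum_w\tilde s_n(w)=o(n^{3-2p}).\]
Insert this and Lemma~\ref{para} in \eqref{mecke}. Then let $T\to\infty$, so that $2\gamma_T\sigma^{-2}\to\theta^{-1}$, and let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{second}]
Since $2p-3<3$, \eqref{dom} allows us to apply Fatou's lemma to the upper limit in \eqref{J}. Use Lemma~\ref{Jlim}, the symmetry of $\cG^{V^\varphi}$ and \eqref{kappa}, and translate back. This gives
\[\limsup_n\N^{(n)}\big(\cL_n^\psi(\phi)^2\big)\le\kappa^2K_0^2\iint\phi(y_1)\phi(y_2)\,\cG^{V^\varphi}\big(U^{y_1,\varphi}U^{y_2,\varphi}\big)(0)\,dy_1dy_2,\]
where now $\varphi=\psi^{y_1}+\psi^{y_2}$.

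Take $\psi=\psi_\eps$. As $\eps\downarrow0$, $I(\varphi)\to\infty$ on $\{L^{y_1}+L^{y_2}>0\}$, by the continuity of $L$. By Fatou's lemma, off $\{y_1,y_2\}$,
\[\liminf_\eps V^{y_i,\varphi}\ge\liminf_\eps V^\varphi\ge V^{y_1,y_2}.\]
Since $V^{y_i,\varphi}\ge V^{y_i}$, it follows that $\limsup_\eps U^{y_i,\varphi}\le U[y_i,V^{y_1,y_2}]$. We also have $U^{y_i,\varphi}\le|\cdot-y_i|^{-p}$ and $\cG^{V^\varphi}\le\cG^0$. The resulting bound is integrable, because $\phi*|\cdot|^{-p}$ is bounded and decays like $|y|^{-p}$. A last application of Fatou's lemma, and \eqref{H2}, complete the proof.
\end{proof}

\appendix
\section{Appendix: Proof of Lemma~\ref{cont}}

(a) Let $k_x=|\cdot-x|^{-p}$, which solves $\frac12\Delta k_x=V^xk_x$ off $x$. Put
\[\tilde U=k_x-\cG^{V^{x,\varphi}}\big((V^{x,\varphi}-V^x)k_x\big).\]
Since $V^{x,\varphi}-V^x$ is bounded and $2<p<3$, the second term lies between $0$ and $C|\cdot-x|^{2-p}$. So $\tilde U$ solves the stated equation and satisfies the stated bounds. As $p-2<1$, uniqueness follows from \eqref{uniq}.

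The maximum principle gives $\tilde U\ge0$. Thus $\tilde U/k_x$ takes values in $[0,1]$ and tends to $1$ at $x$. It solves
\[\big(\tfrac12\Delta+\nabla\log k_x\cdot\nabla\big)(\tilde U/k_x)=(V^{x,\varphi}-V^x)\,\tilde U/k_x,\]
and the operator on the left is the generator of $x+Y$. It\^o's formula gives $\tilde U=U^{x,\varphi}$.

(b) Write $\varphi'=\varphi+\psi^x$, and let
\[W=\N_\cdot\big(1-e^{-\lambda L^x-I(\varphi')}\big),\qquad W_0=\N_\cdot\big(1-e^{-\lambda L^x}\big).\]
Let $\cG^W(z,x)$ be the kernel of $\cG^W$. The Palm formula for the canonical measure \cite[Section 4.1]{DP} gives, for a.e.\ $x$,
\[\N_z\big(L^xe^{-\lambda L^x-I(\varphi')}\big)=\cG^W(z,x),\qquad \N_z\big(L^xe^{-\lambda L^x}\big)=\cG^{W_0}(z,x).\]
The resolvent identity reads
\[\cG^W(\cdot,x)=\cG^{W_0}(\cdot,x)-\cG^W\big((W-W_0)\,\cG^{W_0}(\cdot,x)\big).\]
Multiply by $\lambda^{p-1}$ and let $\lambda\to\infty$. By \eqref{H1}, $\lambda^{p-1}\cG^{W_0}(\cdot,x)\to K_0k_x$. It is bounded by $Ck_x$, because $\N_0(0<L^x\le a)\le C|x|^{-p}a^{p-2}$ for all $a$ \cite[Theorem 1.3(c)]{MP}. Also $W\uparrow V^{x,\varphi'}$, $W_0\uparrow V^x$ and $0\le W-W_0\le V^{\varphi'}$. By dominated convergence and (a),
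\[\N_0\Big(\int\phi(x)\,e^{-I(\varphi+\psi^x)}\lambda^{p-1}L^xe^{-\lambda L^x}dx\Big)\to K_0\int\phi(x)\,U^{x,\varphi+\psi^x}(0)\,dx.\]
Along the sequence in Theorem~\ref{known}, the inner integral converges a.e.\ to $\cL^\psi(\phi)e^{-I(\varphi)}$. It is dominated by the same integral with $\varphi=\psi=0$, which converges in $L^1(\N_0)$ by \eqref{H1} and Scheff\'e's lemma. This proves (b).\qed

\end{document}
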